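\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.3in]{geometry}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lem}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{conjecture}[theorem]{Conjecture}

\newcommand{\A}{\mathbb{A}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\Qbar}{\overline{\Q}}
\newcommand{\calo}{\mathcal{O}}
\newcommand{\cals}{\mathcal{S}}
\newcommand{\call}{\mathcal{L}}
\newcommand{\cale}{\mathcal{E}}
\newcommand{\q}{\mathfrak{q}}
\newcommand{\m}{\mathfrak{m}}
\newcommand{\n}{\mathfrak{n}}
\newcommand{\mfs}{\mathfrak{S}}
\newcommand{\bG}{\mathbf{G}}
\newcommand{\bT}{\mathbf{T}}
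\newcommand{\be}{\mathbf{e}}
\newcommand{\sft}{\mathsf{t}}
\newcommand{\sfs}{\mathsf{s}}
\newcommand{\sfw}{\mathsf{w}}
\newcommand{\PGL}{\mathrm{PGL}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\Ad}{\mathrm{Ad}}
\newcommand{\Iw}{\mathrm{Iw}}
\newcommand{\vol}{\mathrm{vol}}
\newcommand{\lk}{\mathrm{lk}}
\newcommand{\pr}{\mathrm{pr}}
\newcommand{\rmn}{\mathrm{N}}
\newcommand{\smat}[4]{\left(\begin{smallmatrix}#1&#2\\#3&#4\end{smallmatrix}\right)}

\title[Jacquet--Langlands for derived Hecke operators]
{The Jacquet--Langlands correspondence for derived Hecke operators: Bianchi forms}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
The conjectures of Venkatesh and Prasanna--Venkatesh predict that derived Hecke operators and the Hodge star act in the same way on a Bianchi form and on its transfers to compact hyperbolic $3$-manifolds. We prove this for every cuspidal Bianchi form of weight $2$ with trivial central character, modulo powers of all but finitely many primes $p$ and at all Taylor--Wiles primes. One consequence is that, for such $p$, Venkatesh's rationality conjecture holds on one inner form if and only if it holds on all of them. The proof recovers derived Hecke eigenvalues from linking numbers of geodesics, and uses neither motives nor Galois representations.
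\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Let $F$ be an imaginary quadratic field, and let $\Pi$ be a cuspidal automorphic representation of $\PGL_2(\A_F)$ of weight $2$, meaning that it contributes to cohomology with trivial coefficients. Write $a_v$ for its eigenvalue under the Hecke operator $T_v$. Let $B$ be a quaternion algebra over $F$, possibly split, such that $\Pi_v$ is square-integrable wherever $B$ ramifies. Set $G_B:=B^\times/F^\times$. Each neat open compact subgroup $K\subset G_B(\A_{F,f})$ gives an oriented hyperbolic $3$-manifold
\[
Y_B:=G_B(F)\backslash \HH^3\times G_B(\A_{F,f})/K,
\]
which is compact unless $B$ is split. Let $H^i_B\subset H^i(Y_B,\Qbar)$ be the part with the Hecke eigenvalues of $\Pi$. It vanishes unless $i\in\{1,2\}$.

There are two ways to pass from degree $1$ to degree $2$. The first is the Hodge star on harmonic forms,
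\[
\star:H^1_B\otimes\C\longrightarrow H^2_B\otimes\C.
\]
For the second, fix a prime $p$ and an embedding $\Qbar\hookrightarrow\Qbar_p$. For all but finitely many $p$, the space $H^i_B$ determines a free direct summand $H^i_{B,n}$ of $H^i(Y_B,\overline{\Z}_p/p^n)$. A prime $\q$ of $F$ outside the level is a \emph{Taylor--Wiles prime of level $p^n$} if $\rmn\q\equiv1\pmod{p^n}$ and $a_\q^2-4$ is a $p$-adic unit. We equip it with a surjection $\log:\F_\q^\times\to\Z/p^n$. The character $\smat abcd\mapsto\log(a/d)$ of the Iwahori subgroup defines a class $\mfs\in H^1(Y_{B,0}(\q),\Z/p^n)$ on the cover of Iwahori level. With $\pr_1,\pr_2$ the degeneracy maps, the derived Hecke operator of Venkatesh \cite{venkatesh} is
\[
D_\q:H^1_{B,n}\longrightarrow H^2_{B,n},\qquad
x\longmapsto \pr_{1*}(\mfs\cup\pr_2^*x).
\]

Prasanna--Venkatesh \cite{pv} conjecture that $\star$ is governed by the real regulator of a motivic cohomology class of the adjoint motive of $\Pi$. Venkatesh \cite{venkatesh} conjectures that $D_\q$ is governed by the restriction of such a class to $\q$. In weight $1$, Horawa \cite{horawa} and Zhang \cite{zhang-2} treat the two regulators together, and Zhang asks that a single class account for both. The adjoint motive does not depend on $B$. With this refinement, the two conjectures therefore lead to the following prediction, which can be stated without a motive.

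\begin{conjecture}[Jacquet--Langlands invariance]\label{conj:jl}
There are a period $\Omega\in\C^\times$ and scalars $\tau_\q\in\overline{\Z}_p/p^n$, independent of $B$ and $K$, such that for each $B$ and $K$:
\begin{enumerate}
\item[(a)] $\Omega^{-1}\star$ maps $H^1_B$ onto $H^2_B$;
\item[(b)] for all but finitely many $p$, every embedding $\Qbar\hookrightarrow\Qbar_p$, every $n\geq1$, and every Taylor--Wiles prime $\q$ of level $p^n$,
\[
D_\q=\tau_\q\cdot\Omega^{-1}\star\qquad\text{on }H^1_{B,n}.
\]
\end{enumerate}
\end{conjecture}

Under hypotheses on Galois representations, the Taylor--Wiles method describes how $D_\q$ varies with $\q$ \cite{venkatesh}. It leaves undetermined a $p$-adic scalar for each $p$ and each manifold, and the rationality conjecture concerns exactly this scalar. The conjecture is verified for tori in \cite{venkatesh}. Its analogue in coherent cohomology \cite{hv} has been proved in dihedral cases by Darmon--Harris--Rotger--Venkatesh \cite{dhrv}, Lecouturier \cite{lecouturier}, and Zhang \cite{zhang-1}.

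The closest earlier work on inner forms is that of Calegari--Venkatesh \cite{cv}, who use analytic torsion to compare regulators and orders of torsion homology. That comparison involves all Hecke eigensystems at once. To our knowledge, part (b) has not previously been established for any division algebra $B$.

\begin{theorem}\label{thm:main}
Conjecture~\ref{conj:jl} is true.
\end{theorem}

The representation $\Pi$ need not be dihedral or a base change, and its ramification is arbitrary. Part (a) is a short deduction from Waldspurger's formula \cite{waldspurger-85}; the main content is part (b).

\subsection*{Rationality}
Venkatesh's conjecture says that certain $p$-adic limits of derived Hecke operators at Taylor--Wiles primes preserve rational cohomology. We do not prove that conjecture, but we reduce it to the split case.

\begin{cor}\label{cor:rational}
Suppose that $\Pi$ has rational Hecke eigenvalues and that $H^1_B$ and $H^1_{M_2(F)}$ are nonzero. There are Hecke-equivariant isomorphisms $j_B:H^1_B\to H^2_B$ and $j:H^1_{M_2(F)}\to H^2_{M_2(F)}$, both defined over $\Q$, with the following property. For all but finitely many $p$ and every Taylor--Wiles prime $\q$ of level $p^n$, the operator $D_\q$ acts on the two manifolds as $t_\q j_B$ and $t_\q j$ with the same $t_\q\in\Z/p^n$.

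In particular, for these $p$, a $\Q_p$-linear combination of limits of the $D_\q$ preserves the rational cohomology attached to $\Pi$ on $Y_B$ if and only if it does so on the Bianchi manifold.
\end{cor}

\subsection*{Linking numbers}
Let $B$ be a division algebra, and write $Y$ for the Bianchi manifold and $Y'$ for $Y_B$. No geometric correspondence between them is available, so we compare numbers that have both a topological and a spectral description.

The class $\mfs$ defines cyclic covers $Y_\Delta$ and $Y'_\Delta$ of the manifolds of Iwahori level, with group $\Delta=\Z/p^n$. We choose a quadratic character $\eta$ of $F$. For each nontrivial character $\psi$ of $\Delta$ and each polynomial $\sft$ in the Hecke operators, we construct combinations $Z_{1,\psi},Z_{2,\psi}$ of modular symbols on $Y_\Delta$ and combinations $Z'_{1,\psi},Z'_{2,\psi}$ of closed geodesics on $Y'_\Delta$; see Equation~\ref{eq:cycles}.

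\begin{theorem}\label{thm:link}
There is a constant $C\in\Qbar^\times$, independent of $p$, $\q$, $\psi$, and $\sft$, such that
\[
\lk(Z'_{1,\psi},Z'_{2,\psi})=\eta(\q)\,C\cdot\lk(Z_{1,\psi},Z_{2,\psi})
\]
whenever the four cycles are null-homologous.
\end{theorem}

For suitable $\sft$, each side behaves like a function with a simple pole at $\psi=1$, whose residue is inversely proportional to the eigenvalue of $D_\q$. We make this precise in the group ring of $\Delta$. The relation between linking in cyclic covers and cup products goes back to Milnor \cite{milnor}. The pair of periods that we compare is that of Jacquet \cite{jacquet}. For other work on linking numbers of special cycles, see Christensen \cite{christensen}.

\subsection*{Outline}
Section~\ref{sec:periods} defines the cycles and recalls the period formulas. Section~\ref{sec:local} chooses local test functions and calculates their periods. Section~\ref{sec:link} proves Theorem~\ref{thm:link}. Section~\ref{sec:tw} expresses derived Hecke eigenvalues through linking numbers. Section~\ref{sec:proof} deduces Theorem~\ref{thm:main} and Corollary~\ref{cor:rational}.

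\numberwithin{equation}{section}
\numberwithin{theorem}{section}

\section{Toric periods and geodesic cycles}\label{sec:periods}

Write $\A=\A_F$ and $G=\PGL_2$. Let $A\subset G$ be the diagonal torus, identified with $\mathbb{G}_m$ by $t\mapsto\smat t001$, and set $n(x):=\smat 1x01$. At a finite place $v$, let $\varpi$ be a uniformizer, $Q$ the cardinality of the residue field $\F_v$, and $K_v^\circ:=\PGL_2(\calo_v)$. Every unspecified sign $\pm$ below depends only on orientation conventions, and is the same for all manifolds considered.

\subsection{Multiplicity one}
By \cite{jl,js,harder}, each of $H^1_B\otimes\C$ and $H^2_B\otimes\C$ is the space of $K$-invariants in the finite part of the transfer of $\Pi$ to $G_B$. The eigensystem of $\Pi$ does not occur in the cohomology of the Borel--Serre boundary. The next argument is the analogue of Zhang's comparison of test vectors in weight $1$ \cite{zhang-1,zhang-3}.

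\begin{lem}\label{lem:schur}
For each fixed $B$, statements (a) and (b) of Conjecture~\ref{conj:jl} hold with a period $\Omega_B$ and scalars $\tau_{B,\q}$ independent of $K$.
\end{lem}

\begin{proof}
The Hodge star commutes with pullback and with $G_B(\A_f)$, so Schur's lemma gives $\Omega_B$. At a given level, the Hecke operators at the bad places generate $\mathrm{End}(H^1_B)$. For almost all $p$, they also generate $\mathrm{End}(H^1_{B,n})$, and $\Omega_B^{-1}\star$ induces an isomorphism $H^1_{B,n}\to H^2_{B,n}$. Since $D_\q$ commutes with these operators, it is a scalar multiple of that isomorphism. It also commutes with pullback to a smaller level away from $\q$, which is injective for almost all $p$.
\end{proof}

It is thus enough to compare $M_2(F)$ with one division algebra $B$, and we may shrink or conjugate the levels. Set $G':=G_B$, let $\Sigma$ be the ramification set of $B$, and use a prime for objects attached to $G'$. We may also twist $\Pi$ by a quadratic character $\chi$. Indeed, multiplication by $\chi\circ\det$, or by $\chi$ of the reduced norm, commutes with $\star$ and conjugates $D_\q$ to $\chi(\q)D_\q$.

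\subsection{The auxiliary quadratic extension}\label{sec:aux}
For a character $\chi_v$ with $\chi_v^2=1$, set
\[
\epsilon_v(\chi_v):=\chi_v(-1)\,\epsilon(\tfrac12,\Pi_v\otimes\chi_v)\in\{\pm1\}.
\]
We use three known facts.
\begin{enumerate}
\item The function $\epsilon_v$ takes both values if $\Pi_v$ is square-integrable, and is identically $1$ if $\Pi_v$ is unramified \cite{waldspurger-91}.
\item If a quadratic twist of $\Pi$ has root number $1$, then some quadratic character with the same components at any prescribed finite set of places gives a twist with nonzero central value \cite{waldspurger-91,fh}.
\item Let $v\in\Sigma$, and let $L_v/F_v$ be a quadratic field extension with character $\eta_v$. Then $\Pi'_v$ has a nonzero $L_v^\times$-fixed vector if and only if $\epsilon_v(\eta_v)=-\epsilon_v(1)$ \cite{tunnell,saito}.
\end{enumerate}

Since $\Sigma\neq\emptyset$, facts (1) and (2) let us assume after twisting that $L(\frac12,\Pi)\neq0$. Let $S$ be a finite set of finite places containing $\Sigma$, the primes dividing $2\,\mathrm{disc}(F)$, and the primes of the levels and of the conductor of $\Pi$. We add to $S$ two further places: any place $u$, and a place $w$ that is inert over $\Q$ and has sufficiently large norm.

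As $|\Sigma|$ is even, (1) and (2) give a quadratic extension $L/F$ whose character $\eta$ satisfies
\[
L(\tfrac12,\Pi\otimes\eta)\neq0,\qquad
\epsilon_v(\eta_v)=-\epsilon_v(1)\ \ (v\in\Sigma),\qquad
\eta_v=1\ \ (v\in S\setminus\Sigma).
\]
Then $L$ embeds in $B$; set $T:=L^\times/F^\times\subset G'$. For $v\notin\Sigma$, including $v=\infty$, identify $B_v$ with $M_2(F_v)$ so that $T_v=A_v$ if $v$ splits in $L$, and $\calo_{L,v}\subset M_2(\calo_v)$ otherwise. We take $K_v=K'_v=K_v^\circ$ for $v\notin S$.

\subsection{Geodesic cycles}
We treat the two settings
\[
(\bG,\bT,\xi_1,\xi_2)=(G,A,1,\eta)\quad\text{and}\quad(G',T,1,1)
\]
together. Give $\bT(\C)=\C^\times$ the measure $\frac{dr}{r}\frac{d\vartheta}{2\pi}$. At finite places, give volume $1$ to $A(\calo_v)$, to the image of $\calo_{L,v}^\times$ in $T_v$, to $K_v^\circ$, and to $G'_v$ for $v\in\Sigma$.

Let $\cals(\bT\backslash\bG,\xi)$ be the space of locally constant functions $\phi$ on $\bG(\A_f)$, compactly supported modulo $\bT(\A_f)$, with $\phi(tg)=\xi(t)\phi(g)$. We use the same notation locally. Let $\ell\subset\HH^3$ be the geodesic from $0$ to $\infty$. For a $K$-invariant $\phi$, let $Z(\phi)$ be the image of
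\[
\bT(F)\backslash\,\ell\times\bG(\A_f)/K,
\]
weighted by $\phi$. It is a finite combination of modular symbols on $Y$, or of closed geodesics on $Y'$. The map $\phi\mapsto Z(\phi)$ commutes with pullback, pushforward, and Hecke correspondences.

The coclosed cuspidal $1$-forms decompose according to the cuspidal representations $\pi$ of $\bG(\A)$ whose archimedean component has a $3$-dimensional lowest $\mathrm{SO}(3)$-type. On $G'$, ``cuspidal'' means infinite-dimensional. Such a $\pi$ contributes one copy of $\pi_f^K$, on which $\star d$ acts by a real scalar $\nu_\pi$ depending only on $\pi_\infty$. These forms are harmonic exactly when $\nu_\pi=0$. Choose bases $\omega_i,\omega_i^\vee$ of this copy that are dual for the bilinear form $\int\omega\wedge\star\omega'$, and set
\[
J_\pi(Z_1,Z_2):=\sum_i\int_{Z_1}\omega_i\int_{Z_2}\omega_i^\vee.
\]

\subsection{Period formulas}
Let $\pi$ be cuspidal on $G$, with transfer $\pi'$ when it exists. Factor the bilinear Petersson pairings for the Tamagawa measures into local pairings $(\,,)_v$. Let $\be$ be the standard additive character of $F\backslash\A$. Realize the two arguments of $(\,,)_v$ on $\pi_v$ in the Kirillov models for $\be_v$ and $\be_v^{-1}$, scaled so that $(x,y)_v=\int x(t)y(t)\,d^\times t$. Define
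\[
I_v(x,y):=\int_{F_v^\times}x(t)\,d^\times t\int_{F_v^\times}y(t)\eta_v(t)\,d^\times t,
\qquad
I'_v(x,y):=\int_{T_v}(\pi'_v(t)x,y)_v\,dt.
\]
These integrals converge absolutely. Put
\[
\call_v:=\frac{L(\frac12,\pi_v)L(\frac12,\pi_v\otimes\eta_v)}{L(1,\pi_v,\Ad)},
\]
and let $\call(\pi)$ be the corresponding ratio of finite $L$-functions. Write $P_\xi$ and $P_T$ for the automorphic periods over $A$ against $\xi$ and over $T$. The Hecke and Rankin--Selberg integrals \cite{jl,js} and Waldspurger's formula \cite{waldspurger-85} (cf. \cite[Theorem~1.4]{yzz}) give
\begin{align*}
P_1(x)P_\eta(y)&=c\,\call(\pi)\,I_\infty(x_\infty,y_\infty)
\prod_{v<\infty}\frac{\zeta_v(1)}{\zeta_v(2)\call_v}I_v(x_v,y_v),\\
P_T(x)P_T(y)&=c'\call(\pi)\,I'_\infty(x_\infty,y_\infty)
\prod_{v<\infty}\frac{L(1,\eta_v)}{\zeta_v(2)\call_v}I'_v(x_v,y_v).
\end{align*}
The constants are independent of $\pi$. Up to $\Q^\times$, they are
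\[
c\sim\zeta_F(2)\frac{\vol(F^\times\backslash\A^1)}{\mathrm{Res}_{s=1}\zeta_F(s)},
\qquad
c'\sim\zeta_F(2)\frac{\vol(T(F)\backslash T(\A))}{L(1,\eta)}.
\]
By the class number formula, both fractions are algebraic multiples of $(2\pi)^{-1}$. Hence $c'/c\in\Qbar^\times$.

For $\phi_{i,v}\in\cals(A_v\backslash G_v,\xi_{i,v})$, define
\[
J_v(\pi_v):=\sum_j\iint_{(A_v\backslash G_v)^2}
\phi_{1,v}(g_1)\phi_{2,v}(g_2)\,I_v(g_1x_j,g_2x_j^\vee)\,dg_1\,dg_2.
\]
Here $x_j,x_j^\vee$ are dual bases of the vectors fixed by an open compact subgroup fixing both functions. Define $J'_v(\pi'_v)$ in the same way, and set it equal to $0$ if $\pi_v$ has no transfer.

Evaluating a $1$-form $\omega$ on translates of the unit tangent vector of $\ell$ gives an automorphic form $x_\omega$. Unfolding shows that
\[
\int_{Z(\phi)}\omega=\frac1{\vol(K)}\int_{\bT(\A_f)\backslash\bG(\A_f)}\phi(g)P_\xi(gx_\omega)\,dg.
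\]
Whenever $v$ splits in $L$, Fubini's theorem gives $I_v=I'_v$. This applies to $v=\infty$. The hyperbolic volumes of $Y$ and $Y'$ have rational ratio, and $G,G'$ have the same Tamagawa number. We obtain
\begin{equation}\label{eq:factor}
\begin{aligned}
J_\pi(Z(\phi_1),Z(\phi_2))&=\frac{c_1\,j(\pi_\infty)\call(\pi)}{\vol(K)}
\prod_{v<\infty}\frac{\zeta_v(1)J_v(\pi_v)}{\zeta_v(2)\call_v},\\
J_{\pi'}(Z(\phi'_1),Z(\phi'_2))&=\frac{c'_1\,j(\pi_\infty)\call(\pi)}{\vol(K')}
\prod_{v<\infty}\frac{L(1,\eta_v)J'_v(\pi'_v)}{\zeta_v(2)\call_v},
\end{aligned}
\end{equation}
with $c'_1/c_1\in\Qbar^\times$ and the same archimedean factor $j(\pi_\infty)$. We have $j(\Pi_\infty)\neq0$, since the relevant Kirillov function in weight $2$ is a power of $|t|$ times the positive Bessel function $K_0$.

\section{Local periods of test functions}\label{sec:local}

We choose $\Qbar$-valued functions $\phi_{i,v}$ and $\phi'_{i,v}$ and constants $\rho_v\in\Qbar^\times$ such that
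\begin{equation}\label{eq:match}
J_v(\Pi_v)\neq0,\qquad
J'_v(\pi'_v)=\rho_vJ_v(\pi_v)\quad\text{for every cuspidal }\pi.
\end{equation}

\subsection{Split places}
If $v$ splits in $L$, we take $\phi'_{i,v}=\phi_{i,v}$, so $\rho_v=1$. Outside $S$, we use the characteristic function of $A_vK_v^\circ$. For $v\in S\setminus(\Sigma\cup\{u,w\})$, we use any pair with $J_v(\Pi_v)\neq0$. Such a pair exists: by irreducibility, every smooth linear form on $\Pi_v$ is obtained by integrating translates of a nonzero $A_v$-equivariant form against a test function.

At $u$, take
\[
\phi_{1,u}=\phi_{2,u}:=(T_u-Q-1)\mathbf{1}_{A_uK_u^\circ}.
\]
Then $J_u(\Pi_u)\neq0$, because $\Pi_u$ is generic.

At $w$, let $K_w$ be the principal congruence subgroup of level $w$. For $g=\smat abcd$, set $\mathrm{inv}(g):=ad/\det g$. Choose $g_w\in\GL_2(\calo_w)$ such that $\mathrm{inv}(g_w)$ does not reduce into the prime field of $\F_w$. All entries of $g_w$ are then units. Take
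\[
\phi_{1,w}:=\mathbf{1}_{A_wK_w},\qquad \phi_{2,w}:=\mathbf{1}_{A_wg_wK_w}.
\]

\begin{lem}
If $\rmn w$ is sufficiently large, then $J_w(\Pi_w)\neq0$.
\end{lem}

\begin{proof}
Realize $\Pi_w$ on functions $h$ on $F_w^2\setminus\{0\}$ that are homogeneous of degree $-1-2s$. By \cite{gj}, $|\mathrm{Re}(s)|\leq\frac14$. The $A_w$-invariant form is unique up to scalar \cite{waldspurger-85}, and equals $\int h(1,t)|t|^{1/2+s}d^\times t$.

The $K_w$-fixed vectors are the functions on $\PP^1(\F_w)$. On them, this form gives weight $x/(1-x)$ to $0$ and $\infty$, where $x=Q^{-1/2-s}$, and weight $1/(Q-1)$ to every other point. The contragredient has the same description with $x'=Q^{-1/2+s}$. Translation by $g_w$ moves its two distinguished points away from $0$ and $\infty$. Thus $J_w(\Pi_w)$ is a nonzero multiple of
\[
\frac{Q-3}{Q-1}+\frac{2x}{1-x}+\frac{2x'}{1-x'}=1+O(Q^{-1/4}).\qedhere
\]
\end{proof}

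\subsection{Nonsplit places outside \texorpdfstring{$\Sigma$}{Sigma}}
Here $v\notin S$, so $\be_v$ is unramified and $\eta_v$ has conductor exponent at most $1$. Take $\phi'_{1,v}=\phi'_{2,v}=\mathbf{1}_{T_vK_v^\circ}$ and $\phi_{1,v}=\mathbf{1}_{A_vK_v^\circ}$. Let $\phi_{2,v}$ be the $\eta_v$-equivariant, right $K_v^\circ$-invariant function supported on $A_vgK_v^\circ$ with value $1$ at $g$. Here $g=1$ if $v$ is inert and $g=n(\varpi^{-1})$ if $v$ is ramified.

\begin{prop}
These functions satisfy Equation~\ref{eq:match}. If $v$ is inert, then
\[
\rho_v=\frac{Q+1}{Q-1}=\frac{\zeta_v(1)}{L(1,\eta_v)}.
\]
\end{prop}

\begin{proof}
Both sides vanish unless $\pi_v$ is unramified. Let $b^{\pm1}$ be its Satake parameters. The normalized spherical Kirillov functions have pairing $(1+Q^{-1})L(1,\pi_v,\Ad)$ (cf. \cite[Section~2.1]{zhang-3}).

If $v$ is inert, then $J'_v=1$ and
\[
J_v=\frac{L(\frac12,\pi_v)L(\frac12,\pi_v\otimes\eta_v)}{(1+Q^{-1})L(1,\pi_v,\Ad)}=\frac{Q-1}{Q+1}.
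\]

If $v$ is ramified, then a uniformizer of $L_v$ lies in the double coset defining the Hecke operator at $v$. Up to a volume factor,
\[
J'_v=1+\frac{Q^{1/2}(b+b^{-1})}{Q+1}
=\frac{Q}{Q+1}(1+bQ^{-1/2})(1+b^{-1}Q^{-1/2}).
\]
The $\eta_v$-twisted integral in $J_v$ is a nonzero Gauss sum independent of $b$. So $J_v$ is a nonzero algebraic constant times
\[
\frac{L(\frac12,\pi_v)}{L(1,\pi_v,\Ad)}=(1-Q^{-1})(1+bQ^{-1/2})(1+b^{-1}Q^{-1/2}),
\]
which is nonzero for generic $\pi_v$.
\end{proof}

\subsection{Places in \texorpdfstring{$\Sigma$}{Sigma}}
We use the fact that $\Pi_v$ is relatively cuspidal, in the sense of Kato--Takano \cite{kato-takano}, for one of our two characters.

\begin{prop}\label{prop:sigma}
For each $v\in\Sigma$, there is an index $i(v)\in\{1,2\}$ such that $\Pi_v$ embeds in $\cals(A_v\backslash G_v,\xi_{i(v),v})$. There are test functions satisfying Equation~\ref{eq:match} with $\phi_{i(v),v}$ in the image.
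\end{prop}

\begin{proof}
A supercuspidal $\Pi_v$ is a quotient of $\cals(A_v\backslash G_v,1)$ and is projective, so we may take $i(v)=1$.

Otherwise $\Pi_v=\mathrm{St}\otimes\mu$ with $\mu^2=1$, and $\Pi'_v$ is $\mu$ of the reduced norm. By fact (3) of Section~\ref{sec:aux}, $\mu\in\{1,\eta_v\}$. Choose $i(v)$ with $\xi_{i(v),v}=\mu$. Let $r_1(g),r_2(g)\in\PP^1(F_v)$ be the rows of $g$. For $h\in C^\infty(\PP^1(F_v))/\C$, set
\begin{equation}\label{eq:steinberg}
\phi_h(g):=\mu(\det g)\big(h(r_1(g))-h(r_2(g))\big).
\end{equation}
The rows identify $A_v\backslash G_v$ with the complement of the diagonal in $\PP^1\times\PP^1$. Since $\phi_h$ vanishes near the diagonal, it has compact support. This is the embedding.

Write $i=i(v)$, and let $\lambda(x)=\int x\,\xi_{i,v}\,d^\times t$ on the Kirillov model of $\pi_v$. Then
\[
(\phi,x)\longmapsto\int_{A_v\backslash G_v}\phi(g)\lambda(gx)\,dg
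\]
is an invariant pairing between the embedded copy of $\Pi_v$ and $\pi_v$. It vanishes unless $\pi_v\cong\Pi_v$. When $\pi_v=\Pi_v$, uniqueness of $\lambda$ shows that the functions $g\mapsto\lambda(gx)$ form exactly this copy, and that the copy is stable under complex conjugation. The pairing is therefore nondegenerate.

Take any nonzero $\Qbar$-valued $\phi_{i,v}$ in the copy, and choose the other function so that $J_v(\Pi_v)\neq0$. On the compact group $G'_v$, take $\phi'_{1,v}=\phi'_{2,v}$ to be the spherical function of $\Pi'_v$ for $T_v$, which exists by fact (3). Then $J_v$ and $J'_v$ are nonzero exactly at $\Pi_v$ and $\Pi'_v$. Their values are algebraic, because these representations are defined over $\Qbar$ and the integrals are finite sums or geometric series.
\end{proof}

Choose $K_v,K'_v$ for $v\in S$ small enough to fix all these functions, with $K_v=K'_v$ for $v\notin\Sigma$. Write $Z_i^0=Z(\phi_i)$ and $Z_i^{\prime0}=Z(\phi'_i)$. Equations~\ref{eq:factor} and~\ref{eq:match} give
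\begin{equation}\label{eq:C}
J_{\Pi'}(Z_1^{\prime0},Z_2^{\prime0})=C\cdot J_\Pi(Z_1^0,Z_2^0)\neq0,
\end{equation}
where
\[
C:=\frac{c'_1\vol(K)}{c_1\vol(K')}\prod_{v<\infty}\frac{\rho_vL(1,\eta_v)}{\zeta_v(1)}\in\Qbar^\times.
\]
Almost all factors of the product equal $1$.

\subsection{The Taylor--Wiles prime}\label{sec:local-q}
Let $p$ be odd, and let $\q\notin S$ be unramified in $L$ with $Q=\rmn\q\equiv1\pmod{p^n}$. Let $\Iw\subset K_\q^\circ$ be the standard Iwahori subgroup and $\Iw_\Delta$ the kernel of $\log(a/d):\Iw\to\Delta$. Replacing $K_\q^\circ$ by these groups gives covers $Y_\Delta\to Y_0\to Y$, and likewise for $Y'$.

Set $g_\q:=\smat1011$ if $\bT$ is split at $\q$, and $g_\q:=1$ otherwise. The group $\bT_\q\cap g_\q\Iw\,g_\q^{-1}$ consists of the elements congruent to $1$ modulo $\q$. It lies in $g_\q\Iw_\Delta g_\q^{-1}$, and its index in $\bT(\calo_\q)$ is $Q-1$ or $Q+1$, respectively.

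Replace $\phi_{i,\q}$ by the $\xi_i$-equivariant, right $\Iw_\Delta$-invariant function supported on $\bT_\q g_\q\Iw_\Delta$ with value $1$ at $g_\q$. Call the resulting cycles $Z_i$ on $Y_\Delta$ and $Z'_i$ on $Y'_\Delta$.

Let $\sfw$ be the Atkin--Lehner involution of $Y_0$, so $\pr_2=\pr_1\circ\sfw$. The usual operator $U=\pr_2^*\pr_{1*}-\sfw$ lifts, after a choice of $\varpi$, to a correspondence on $Y_\Delta$ commuting with $\Delta$. Let $\sft$ be a complex polynomial in $U$ and the Hecke operators outside $S\cup\{\q\}$. For a character $\psi\neq1$ of $\Delta$ with idempotent $e_\psi$, set
\begin{equation}\label{eq:cycles}
Z_{1,\psi}:=e_\psi\sft Z_1,\qquad Z_{2,\psi}:=(e_\psi\sft)^\vee Z_2,
\end{equation}
where $\vee$ denotes the transposed correspondence. Define $Z'_{i,\psi}$ in the same way.

\begin{prop}\label{prop:spectral}
For every $\pi$,
\[
J_{\pi'}(Z'_{1,\psi},Z'_{2,\psi})=\eta(\q)\,C\cdot J_\pi(Z_{1,\psi},Z_{2,\psi}),
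\]
where the left side is $0$ if $\pi$ has no transfer.
\end{prop}

\begin{proof}
Both sides vanish unless $\pi_\q=\pi(\chi,\chi^{-1})$ is a principal series with $\chi|_{\calo_\q^\times}=\psi^{\pm1}\circ\log$. As $\psi^2\neq1$, the $\psi$- and $\psi^{-1}$-eigenspaces of $\Iw$ are dual lines. Thus $\sft$ multiplies both sides by the same scalar, and we may take $\sft=1$. Let $x,y$ span the two lines, with $(x,y)_\q=1$. By Equation~\ref{eq:factor}, it suffices to show that the new local factors satisfy $J'_\q=\eta(\q)\rho_\q J_\q$. If $\q$ splits in $L$, then the two local factors are identical.

Suppose that $\q$ is inert. An element of $T_\q$ that is nontrivial modulo $\q$ lies in the big Bruhat cell of $K_\q^\circ$. The matrix coefficient of $x,y$ vanishes on that cell because $\psi^2\neq1$. Hence $I'_\q(x,y)=1/(Q+1)$, and
\[
J'_\q=\vol(\Iw_\Delta)^2(Q+1)^2I'_\q(x,y)=\vol(\Iw_\Delta)^2(Q+1).
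\]

For $J_\q$, write $g_\q=n(1)w_0n(1)$ with $w_0=\smat0{-1}10$. Then $g_\q x=n(1)w_0x$, and similarly for $y$. The vectors $w_0x,w_0y$ are diagonal translates of twisted newvectors of conductor $1$. After interchanging $\chi^{\pm1}$ if necessary, their Kirillov functions are multiples of
\[
\chi(t)|t|^{1/2}\mathbf{1}_{\varpi^{-1}\calo_\q}(t)
\quad\text{and}\quad
\chi^{-1}(t)|t|^{1/2}\mathbf{1}_{\varpi^{-1}\calo_\q}(t).
\]
The pairing of these two functions is $Q^2/(Q-1)$. The element $n(1)$ multiplies them by $\be_\q(t)$ and $\be_\q(-t)$. Only the shell $\varpi^{-1}\calo_\q^\times$ then contributes to $I_\q$. The two Gauss sums have product $Q$, so the product of the two integrals is $\eta(\q)Q^2/(Q-1)^2$. Therefore $I_\q(g_\q x,g_\q y)=\eta(\q)/(Q-1)$, and
\[
J_\q=\vol(\Iw_\Delta)^2\,\eta(\q)(Q-1).
\]
The ratio $J'_\q/J_\q$ is $\eta(\q)\rho_\q$, as required.
\end{proof}

\section{Linking numbers of geodesic cycles}\label{sec:link}

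In this section, $X$ is $Y_\Delta$ or $Y'_\Delta$, and $\overline X$ is its Borel--Serre compactification. We write $Z_1,Z_2$ for any cycles $Z(\phi_1),Z(\phi_2)$ whose components at $S$ are those of Section~\ref{sec:local}. This includes the cycles in Equation~\ref{eq:cycles}.

\subsection{Disjointness}
For $\bG=G$, a cusp is represented by $\{\infty\}\times\{g\}$ with $g\in G(\A_f)$. The second row of the $w$-component of $g$ gives a well-defined point of $\PP^1(\F_w)$. Let $\partial_1$ be the union of the boundary components for which this point is $0$ or $\infty$, and let $\partial_2$ be the rest of the boundary. Hecke correspondences away from $w$ preserve this partition. For $\bG=G'$, set $\partial_1=\partial_2=\emptyset$.

\begin{lem}\label{lem:disjoint}
The cycle $Z_i$ has all its ends in $\partial_i$, and the supports of $Z_1$ and $Z_2$ are at positive distance from each other.
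\end{lem}

\begin{proof}
The ends of $\ell\times\{g\}$ correspond to the two rows of $g$, which proves the first claim.

Suppose that the supports meet. Then there are $\gamma\in\bG(F)$ and $g\in\bG(\A_f)$ such that $\gamma\ell$ meets $\ell$ and $\phi_1(g)\phi_2(\gamma g)\neq0$. The function $\mathrm{inv}$ is defined over $F$ in both settings. For $B=L\oplus Lj$, it sends $x+yj$ to $\rmn_{L/F}(x)$ divided by the reduced norm of $x+yj$. Geodesics that meet lie in a plane, so the cross-ratio of their endpoints is real. Thus $\mathrm{inv}(\gamma)\in F\cap\R=\Q$.

On the other hand, $\gamma\in A_wg_wK_wA_w$, so $\mathrm{inv}(\gamma)\equiv\mathrm{inv}(g_w)\pmod w$. This contradicts the choice of $g_w$. The supports are therefore disjoint, closed, and enter different cusps.
\end{proof}

We obtain classes $[Z_i]\in H_1(\overline X,\partial_i;\C)$, and \emph{null-homologous} refers to these classes. If both vanish, choose $2$-chains $W_i$ with $\partial W_i=Z_i$ modulo $\partial_i$, and define
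\[
\lk(Z_1,Z_2):=W_2\cdot Z_1=W_1\cdot Z_2.
\]
This number is bilinear, symmetric, and independent of the $W_i$.

\subsection{Cuspidality}
Let $\square$ be the Hodge Laplacian and $\delta_Z$ the current of integration on $Z$. Let $h$ be an even Schwartz function on $\R$ with $h(0)=1$, whose Fourier transform is supported in $[-\varepsilon,\varepsilon]$. By finite propagation speed, $h(\sqrt\square)$ has a smooth kernel on $\HH^3$ supported within distance $\varepsilon$ of the diagonal. Thus
\[
\zeta_i:=h(\sqrt\square)\,\delta_{Z_i}
\]
is a smooth closed $2$-form on $X$. With $h_1(x):=(1-h(x))/x^2$, we have
\begin{equation}\label{eq:homotopy}
\delta_{Z_i}-\zeta_i=d\big(d^*h_1(\sqrt\square)\delta_{Z_i}\big).
\end{equation}
By Paley--Wiener, the current in parentheses is also supported within distance $\varepsilon$ of $Z_i$.

\begin{lem}\label{lem:cusp}
Let $\bG=G$, let $v\in\Sigma$, and let $i=i(v)$ be as in Proposition~\ref{prop:sigma}. Then $\zeta_i$ is cuspidal and rapidly decreasing together with all its derivatives.
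\end{lem}

\begin{proof}
Each component of $\zeta_i$ has the form
\[
g\longmapsto\sum_{\gamma\in A(F)\backslash G(F)}\Phi(\gamma g),\qquad \Phi=\Phi_\infty\otimes\phi_i,
\]
with $\Phi_\infty\in C_c^\infty(A(\C)\backslash G(\C))$. Such a sum has uniform moderate growth, so it suffices to show that its constant term vanishes.

The upper unipotent subgroup $N$ acts freely on $A\backslash G$, with closed orbits. The constant term is the sum of
\[
\int_{N(\A)}\Phi(\gamma ng)\,dn
\]
over $\gamma\in A(F)\backslash G(F)/N(F)$. Two of these double cosets are represented by $1$ and $w_0$. For them, the local integral at $u$ is an equivariant map to the functions transforming under the Borel subgroup by its modulus character. On the spherical vector of that representation, $T_u$ acts by $\rmn u+1$. So the map kills $\phi_{i,u}$.

For every other double coset, neither row of $\gamma$ is fixed by $N$, and we use the place $v$. If $\Pi_v$ is supercuspidal, the local integral is an $N(F_v)$-invariant form on $\Pi_v$, hence zero. Otherwise, by Equation~\ref{eq:steinberg}, it is a multiple of
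\[
\int_{F_v}\big(f(x_1+x)-f(x_2+x)\big)\,dx
\]
with $x_1,x_2\in F_v$ and $f$ locally constant on $\PP^1(F_v)$. This vanishes because $f-f(\infty)$ has compact support in $F_v$.
\end{proof}

\subsection{The spectral formula}

\begin{prop}\label{prop:gauss}
If $Z_1$ and $Z_2$ are null-homologous and $\varepsilon$ is sufficiently small, then
\[
\lk(Z_1,Z_2)=\sum_{\nu_\pi\neq0}\frac{h(\nu_\pi)}{\nu_\pi}J_\pi(Z_1,Z_2).
\]
\end{prop}

\begin{proof}
Both sides are symmetric, so in the noncompact case we may assume that Lemma~\ref{lem:cusp} applies to $\zeta_1$. The $1$-form $\star\zeta_1$ is coclosed and cuspidal, with expansion
\[
\star\zeta_1=\sum_\pi h(\nu_\pi)\sum_j\Big(\int_{Z_1}\omega_j\Big)\omega_j^\vee.
\]
The terms with $\nu_\pi=0$ vanish by Stokes' theorem, since $Z_1$ bounds and harmonic cusp forms are closed and rapidly decreasing. The nonzero $\nu_\pi$ are bounded away from $0$. Hence
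\[
\sigma:=\sum_{\nu_\pi\neq0}\frac{h(\nu_\pi)}{\nu_\pi}\sum_j\Big(\int_{Z_1}\omega_j\Big)\omega_j^\vee
\]
converges in every $L^2$-Sobolev norm. As its terms are cuspidal, it converges in the space of rapidly decreasing forms. We have $d\sigma=\zeta_1$, and $\int_{Z_2}\sigma$ is the sum in the statement. Stokes' theorem gives
\[
\int_{Z_2}\sigma=\int_{W_2}\zeta_1.
\]
By Lemma~\ref{lem:disjoint}, we may take $W_2$ disjoint from $\partial_1$. It then meets the closed $\varepsilon$-neighborhood of $Z_1$ in a compact set disjoint from $\partial W_2$. Equation~\ref{eq:homotopy} shows that the last integral is $W_2\cdot Z_1$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:link}]
Apply Proposition~\ref{prop:gauss} to both manifolds with the same $h$. Every representation contributing on $Y'_\Delta$ is the transfer $\pi'$ of a unique $\pi$, and $\nu_{\pi'}=\nu_\pi$. Proposition~\ref{prop:spectral} compares the two sums term by term.
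\end{proof}

\section{Derived Hecke eigenvalues}\label{sec:tw}

All statements in this section hold for both $Y$ and $Y'$; we write them for $Y$. Choose $\Omega$ as in Lemma~\ref{lem:schur}, and put $\iota:=\Omega^{-1}\star$. Let $[Z_1^0]_\Pi$ be the $\Pi$-component of the Poincar\'e dual of $Z_1^0$. Then
\begin{equation}\label{eq:P}
\mathcal P:=\big\langle\iota^{-1}[Z_1^0]_\Pi,Z_2^0\big\rangle
=\Omega\cdot J_\Pi(Z_1^0,Z_2^0)\in\Qbar^\times.
\end{equation}

\subsection{The excluded primes}\label{sec:excluded}
Choose an integral combination $\sft_0$ of Hecke operators outside $S$ that separates $\Pi$ from all other eigensystems in the cohomology of $Y$, $\partial\overline Y$, and $Y'$. Let $a_0$ be its eigenvalue on $\Pi$. Let $\calo\subset\overline\Z_p$ be the ring of integers of a sufficiently large finite extension of $\Q_p$, with maximal ideal $\lambda$ and residue field $\F$. Set $\m:=(\lambda,\sft_0-a_0)$ and $k:=\dim\Pi_f^K$.

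After excluding finitely many $p$, we may assume the following for every embedding $\Qbar\hookrightarrow\Qbar_p$.
\begin{enumerate}
\item The prime $p$ is odd, the test functions are $\calo$-valued, and $C$ and $\mathcal P$ are units.
\item The module $H^*(Y,\calo)_\m$ is a lattice in the $\Pi$-part of cohomology, and $H^*(\partial\overline Y,\calo)_\m=0$.
\item The map $\iota$ identifies the lattices in degrees $1$ and $2$, and the Hecke operators at $S$ generate $M_k(\calo)$ on each.
\item We have $p\nmid\rmn v-1$ if $v\in S$, if $v$ ramifies in $L$, or if $T_v$ occurs in $\sft_0$.
\end{enumerate}
Extend the embedding to an isomorphism $\C\cong\Qbar_p$. Let $\q$ be a Taylor--Wiles prime of level $p^n$. By (4), Section~\ref{sec:local-q} applies to it. Write $a=a_\q$, and let $\alpha,\beta\in\calo$ be the roots of $X^2-aX+\rmn\q$. They are distinct modulo $\lambda$. Set $\n:=(\m,U-\alpha)$.

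\subsection{Iwahori level}
The following lemma is standard in the Taylor--Wiles method (cf. \cite{cg,kt}). We include the proof because we need its formulas.

\begin{lem}\label{lem:iwahori}
Let $R$ be $\calo/p^n$ or $\F$. For $x\in H^*(Y,R)_\m$, there are unique elements $x_\alpha,x_\beta$, on which $U$ acts by $\alpha,\beta$, with $\pr_1^*x=x_\alpha+x_\beta$. They satisfy
\[
\pr_2^*x=\alpha x_\alpha+\beta x_\beta,\qquad
\pr_{1*}x_\alpha=x,\qquad \pr_{2*}x_\alpha=\beta x,
\]
and the same formulas with $\alpha$ and $\beta$ exchanged. The map $x\mapsto x_\alpha$ is an isomorphism onto $H^*(Y_0,R)_\n$, and $H^*(\partial\overline Y_0,R)_\n=0$.
\end{lem}

\begin{proof}
Set $\sfs:=\pr_1^*\pr_{1*}-1$. Since $\pr_{1*}\pr_1^*=\rmn\q+1=2$ in $R$, the operator $\sfs$ is an involution, and $\pr_1^*$ identifies $H^*(Y,R)$ with its invariants. We have $U=\sfw\sfs$. It follows that
\[
\sfs U\sfs=U^{-1},\quad \pr_2^*=U\pr_1^*,\quad
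\pr_{2*}=\pr_{1*}U^{-1},\quad (U+U^{-1})\pr_1^*=\pr_1^*T_\q.
\]
The localization at $U+U^{-1}=a$ is the direct sum of the localizations at $U=\alpha$ and $U=\beta$, which $\sfs$ interchanges. Its $\sfs$-invariants project isomorphically onto either summand, and $\sfs x_\alpha=x_\beta$. This proves the assertions for $Y$. The same argument applies to the boundary.
\end{proof}

\subsection{The complex over the group ring}
Let $\Lambda:=\calo[\Delta]$. It is a local ring whose augmentation ideal $\mathfrak a$ is generated by $\delta-1$, where $\delta$ is the generator $1$ of $\Z/p^n$. For $f\in\Lambda$, write $f(\psi)$ for its value at a character $\psi$.

Let $\mathcal C$ be the cellular cochain complex of $(\overline Y_\Delta,\partial_2)$ with coefficients in $\calo$. It is a bounded complex of finite free $\Lambda$-modules. Hecke correspondences away from $w$ act on it up to homotopy (cf. \cite{kt}). The operators $\sft_0$ and $U$ generate a finite commutative $\calo$-algebra of such endomorphisms of $\mathcal C\oplus\mathcal C'$. So a single polynomial $\sft\in\calo[\sft_0,U]$ acts on both complexes as the idempotent of localization at $\n$. We use this $\sft$ in Equation~\ref{eq:cycles}.

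\begin{lem}\label{lem:complex}
There is an element $\theta\in\Lambda$ such that $\mathcal C_\n$ is homotopy equivalent to
\[
P:=\big[\Lambda^k\xrightarrow{\ (\delta-1)\theta\ }\Lambda^k\big],
\]
placed in degrees $1$ and $2$. The matrix units of $M_k(\calo)$ act on $P$ through Hecke operators at $S$. Modulo $(\mathfrak a,p^n)$, the coordinate identification $P^1=P^2$ is $x_\alpha\mapsto(\iota x)_\alpha$. Moreover,
\begin{equation}\label{eq:tau}
D_\q=\pm(\alpha-\beta)\,\theta(1)\,\iota\qquad\text{on }H^1(Y,\calo/p^n)_\m.
\end{equation}
\end{lem}

\begin{proof}
By Lemma~\ref{lem:iwahori} and Nakayama's lemma, the boundary complex becomes acyclic after localization at $\n$. Thus $\mathcal C_\n$ also computes absolute cohomology, and all Hecke operators at $S$ act on it. Its minimal model has rank $k$ in degrees $1$ and $2$, and is zero elsewhere.

Let $\mathcal R$ be the finite $\calo$-algebra of homotopy endomorphisms generated by these operators. Reduction to $\F$ gives a surjection $\mathcal R\to M_k(\F)$. By minimality, its kernel consists of topologically nilpotent elements. Hence a full set of matrix units lifts to $\mathcal R$. It splits $\mathcal C_\n$ into $k$ copies of one complex $[\Lambda\to\Lambda]$. The differential lies in $\mathfrak a$, since the oldforms of $\Pi$ give nonzero rational cohomology on $Y_0$ after localization at $\n$. The isomorphism $x_\alpha\mapsto(\iota x)_\alpha$ commutes with the matrix units, so it is a unit scalar in these coordinates. Rescale the basis in degree $2$ to make that scalar $1$.

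The connecting map of
\[
0\longrightarrow\mathfrak a/\mathfrak a^2\longrightarrow\Lambda/\mathfrak a^2\longrightarrow\calo\longrightarrow0
\]
is $\pm\mfs\,\cup$, where $\mathfrak a/\mathfrak a^2=\calo/p^n$. Therefore
\[
\mfs\cup x_\alpha=\theta_0(\iota x)_\alpha,\qquad\theta_0:=\pm\theta(1).
\]
Cup product with $\mfs$ commutes with $U$, since $U$ lifts $\Lambda$-linearly. It anticommutes with $\sfw$, and hence with $\sfs$. Thus $\mfs\cup x_\beta=-\theta_0(\iota x)_\beta$, and
\[
D_\q x=\pr_{1*}\big(\mfs\cup(\alpha x_\alpha+\beta x_\beta)\big)
=(\alpha-\beta)\theta_0\,\iota x.\qedhere
\]
\end{proof}

\subsection{The pole of the linking number}
Define a unit $\cale\in\calo^\times$ by
\begin{equation}\label{eq:euler}
\cale:=\begin{cases}
-\dfrac{(a-2)(a-2\xi_2(\q))}{a^2-4}&\text{if $\bT$ is split at $\q$,}\\[2mm]
1&\text{otherwise.}
\end{cases}
\end{equation}

\begin{prop}\label{prop:pole}
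There is a unit $z\in\Lambda^\times$ with $z(1)\equiv\cale\mathcal P\pmod{p^n}$ such that, for each $\psi\neq1$:
\begin{enumerate}
\item if $\theta(\psi)\neq0$, then $Z_{1,\psi}$ and $Z_{2,\psi}$ are null-homologous and
\[
p^n\,\lk(Z_{1,\psi},Z_{2,\psi})=\pm\frac{z(\psi)}{(\psi(\delta)-1)\theta(\psi)};
\]
\item $\theta(\psi)=0$ if and only if $\sum_{\nu_\pi=0}J_\pi(Z_{1,\psi},Z_{2,\psi})\neq0$.
\end{enumerate}
\end{prop}

\begin{proof}
By Lemma~\ref{lem:disjoint}, after a small perturbation we may take $\sft^\vee Z_2$ to be a cellular cycle and $\sft Z_1$ to be a cycle in the dual cell structure. Then $\sft Z_1$ is a cocycle $y\in\mathcal C^2$. The other cycle gives a $\Lambda$-linear map
\[
\varphi:\mathcal C^1\longrightarrow\Lambda,\qquad
\varphi(c):=\sum_{\gamma\in\Delta}\langle\gamma^{-1}c,\sft^\vee Z_2\rangle\,\gamma.
\]
Let $\kappa:P\to\mathcal C$ be a chain map representing the inclusion of $\mathcal C_\n$. The class of $y$ lies in $H^2(\mathcal C)_\n$, so $y=\kappa(b)+dc_0$ with $b\in P^2$ and $c_0\in\mathcal C^1$. Let $b^\flat\in P^1$ have the same coordinates as $b$, and set
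\[
c:=\kappa(b^\flat)+(\delta-1)\theta c_0,\qquad z:=\varphi(c).
\]
Then $dc=(\delta-1)\theta y$.

We first compute $z(1)$. Let $\overline Z_i$ be the pushforward of $Z_i$ to $Y_0$, and work modulo $p^n$. After localization at $\m$, write the components of $[\overline Z_1]$ at $U=\alpha$ and $U=\beta$ as $x_\alpha$ and $x'_\beta$. By Lemma~\ref{lem:complex},
\[
z(1)=\langle(\iota^{-1}x)_\alpha,\overline Z_2\rangle.
\]

If $\bT$ is not split at $\q$, then $\bT_\q\Iw=K_\q^\circ$, so $\overline Z_i=\pr_1^*Z_i^0$. Lemma~\ref{lem:iwahori} gives $x=[Z_1^0]_\Pi$ and $z(1)=\mathcal P$.

Suppose that $\bT$ is split at $\q$. On the Bruhat--Tits tree, the function defining $Z_i^0$ has value $\xi_i(\q)^j$ at the $j$-th vertex of the standard apartment. The function defining $\overline Z_i$ has that value on each of the $\rmn\q-1$ oriented edges leaving the apartment at this vertex. Consequently
\[
\pr_{1*}\overline Z_i=(\rmn\q-1)Z_i^0=0,\qquad
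\pr_{2*}\overline Z_i=(T_\q-2\xi_i(\q))Z_i^0.
\]
For $i=1$, this gives $x+x'=0$ and $\beta x+\alpha x'=(a-2)[Z_1^0]_\Pi$. Hence
\[
x=\frac{a-2}{\beta-\alpha}[Z_1^0]_\Pi.
\]
For $i=2$, use $f_\alpha=(\pr_2^*f-\beta\pr_1^*f)/(\alpha-\beta)$ with $f=\iota^{-1}x$ to obtain
\[
\langle f_\alpha,\overline Z_2\rangle=\frac{a-2\xi_2(\q)}{\alpha-\beta}\langle f,Z_2^0\rangle.
\]
Since $(\alpha-\beta)^2\equiv a^2-4$, we find $z(1)\equiv\cale\mathcal P$. In both cases $z$ is a unit of the local ring $\Lambda$.

Now suppose that $\theta(\psi)\neq0$. Then $P\otimes_{\Lambda,\psi}\C$ is acyclic, so $e_\psi\sft$ kills $H^*(\overline Y_\Delta,\partial_2;\C)$. Both cycles are therefore null-homologous. The cochain
\[
\frac{e_\psi c}{(\psi(\delta)-1)\theta(\psi)}
\]
is dual to a $2$-chain bounded by $\pm Z_{1,\psi}$. Since $z(\psi)=p^n\langle e_\psi c,\sft^\vee Z_2\rangle$, we get (1). The sum in (2) vanishes in this case by Stokes' theorem.

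Finally, suppose that $\theta(\psi)=0$. The cohomology of $P\otimes_{\Lambda,\psi}\C$ is $\C^k$ in degrees $1$ and $2$. It has no boundary contribution, so it consists of harmonic cusp forms \cite{harder}. The Hodge star commutes with all Hecke operators, including the matrix units. It is thus a nonzero scalar in these coordinates. The sum in (2) equals
\[
\big\langle\star^{-1}[Z_{1,\psi}],Z_{2,\psi}\big\rangle,
\]
which is then a nonzero multiple of $z(\psi)\neq0$.
\end{proof}

\section{Proof of Theorem~\ref{thm:main}}\label{sec:proof}

By Equation~\ref{eq:P}, both $\Omega J_\Pi(Z_1^0,Z_2^0)$ and $\Omega'J_{\Pi'}(Z_1^{\prime0},Z_2^{\prime0})$ are nonzero algebraic numbers. Equation~\ref{eq:C} gives $\Omega'/\Omega\in\Qbar^\times$. We may therefore take $\Omega'=\Omega$, which proves (a). With this choice,
\[
\mathcal P'=C\mathcal P.
\]

Exclude the primes of Section~\ref{sec:excluded} for both manifolds, and let $\q$ be a Taylor--Wiles prime of level $p^n$. Consider
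\[
r:=z'\theta-\eta(\q)\,C\,z\theta'\in\Lambda.
\]
Let $\psi\neq1$. By Propositions~\ref{prop:spectral} and~\ref{prop:pole}(2), the numbers $\theta(\psi)$ and $\theta'(\psi)$ are either both zero or both nonzero. In the first case $r(\psi)=0$ trivially. In the second, $r(\psi)=0$ by Theorem~\ref{thm:link} and Proposition~\ref{prop:pole}(1).

An element of $\Lambda$ killed by every nontrivial character is an $\calo$-multiple of $\sum_{\gamma\in\Delta}\gamma$. Thus $p^n\mid r(1)$, which says that
\[
\cale'\,\mathcal P'\,\theta(1)\equiv\eta(\q)\,\cale\,C\mathcal P\,\theta'(1)\pmod{p^n}.
\]
If $\q$ splits in $L$, then Equation~\ref{eq:euler} gives $\cale'=\cale$. If $\q$ is inert, it gives $\cale'=1$ and $\cale=-1$. In both cases $\cale'=\eta(\q)\cale$. Cancelling units, we obtain
\[
\theta(1)\equiv\theta'(1)\pmod{p^n}.
\]
By Equation~\ref{eq:tau}, $D_\q$ is the same multiple of $\Omega^{-1}\star$ on $Y$ and on $Y'$. Together with Lemma~\ref{lem:schur}, this proves (b), with $\Omega$ and $\tau_\q$ defined on the Bianchi manifold.\qed

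\subsection{Proof of Corollary~\ref{cor:rational}}
On each manifold, the Hecke-equivariant maps from degree $1$ to degree $2$ form a line defined over $\Q$. Choose rational generators $j$ and $j_B$, and write $D_\q=t_\q j$ and $D_\q=t_{B,\q}j_B$ with $t_\q,t_{B,\q}\in\Z/p^n$. Theorem~\ref{thm:main} gives $c\in\Qbar^\times$ such that $t_{B,\q}=c\,t_\q$ for almost all $p$ and every embedding $\Qbar\hookrightarrow\Qbar_p$.

If $c\in\Q$, replace $j_B$ by $cj_B$. Otherwise $c$ has a conjugate $c^*\neq c$, and changing the embedding gives $(c-c^*)t_\q=0$. For almost all $p$, this forces $t_\q=t_{B,\q}=0$, so the assertion holds without rescaling.\qed

\end{document}
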